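\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{subsection}

\newcommand{\C}{\mathbb C}
\newcommand{\bO}{\mathbf O}
\newcommand{\bF}{\mathbf F}
\newcommand{\Gr}{\mathbf{Gr}}
\newcommand{\Ge}{\mathsf G_{\bar0}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fG}{\mathfrak G}
\newcommand{\fE}{\mathfrak E}
\newcommand{\fD}{\mathfrak D}
\newcommand{\osp}{\mathfrak{osp}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\perf}{\mathrm{perf}}
\DeclareMathOperator{\Hom}{Hom}
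\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Whit}{Whit}

\begin{document}

\title{Orthosymplectic Satake equivalence in arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the orthosymplectic Satake equivalence of Braverman, Finkelberg and Travkin from $\osp(2n|2n)$ and $\osp(2n|2n-2)$ to $\osp(2k|2l)$ for all $k,l$, and prove its analogue for $\mathfrak f(4)$. Together with the known general linear case, this settles the untwisted Gaiotto conjecture of cotangent type. It also gives the local equivalence predicted by Ben-Zvi, Sakellaridis and Venkatesh for all orthogonal Bessel models.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Reminder on \cite{BFT}}
Put $\bO=\C[\![t]\!]\subset\bF=\C(\!(t)\!)$. A basic classical supergroup $\mathsf G$ has a degeneration $\underline{\mathsf G}$, with the same even and odd parts, in which odd elements supercommute. Braverman, Finkelberg and Travkin \cite[Theorem 2.2.1]{BFT} realize $D^b\Rep(\underline{\mathrm{SOSp}}(2k|2l))$ as the $\SO(N-1,\bO)$-equivariant derived category of the affine Grassmannian of $\SO_N$. Their theorem requires $k=l$ (then $N=2l+1$) or $k=l+1$ (then $N=2k$).

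\subsection{Arbitrary rank}
Let $k,l\geq1$ be arbitrary, and let $M<N$ be the numbers $2k$ and $2l+1$ in increasing order. The Bessel model for $\SO_M\subset\SO_N$ involves a unipotent subgroup $U\subset\SO_N$ and a character $\chi$ of $U(\bF)$. Theorem~\ref{main} gives an equivalence
\[
D^b\Rep(\underline{\mathrm{SOSp}}(2k|2l))\simeq
SD^{\SO(M,\bO)\ltimes U(\bF),\chi}(\Gr_{\SO_N})^{\rm lc},
\]
where the right side consists of locally compact D-modules with coefficients in super vector spaces. This equivalence

(i) is exact for the perverse $t$-structure;

(ii) respects the actions of the derived Satake categories of $\SO_M$ and $\SO_N$;

(iii) matches compactness with nilpotent support;

(iv) is quantized by loop rotation (Theorem~\ref{quantum}).

\noindent The same holds for $\underline{\mathrm F}(4)$, with $\PGL_2\subset\mathrm{PSp}_6$ in place of $\SO_M\subset\SO_N$.

\subsection{Conjectures of Gaiotto and of Ben-Zvi, Sakellaridis and Venkatesh}
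These equivalences are instances of \cite[Conjecture 7.5.1]{BZSV}. They are also the untwisted form of Gaiotto's conjectures \cite[\S3.2]{BFT}, stated for supergroups of cotangent type as \cite[Conjecture 1.1.2]{TY2}. The families of cotangent type are $\mathfrak{gl}(M|N)$, $\osp(2k|2l)$ and $\mathfrak f(4)$, see \cite{FU}; the degeneration of $D(2,1;\alpha)$ is that of $\osp(4|2)$.

The general linear case is proved in \cite{BFGT,TY1}. As far as we know, the only other untwisted cases of cotangent type established so far are the two series of \cite{BFT}. Twisted versions are proved in \cite{FTY} (for $\mathfrak f(4)$ at generic level) and in \cite{TY2} (on the affine flag variety). The paper \cite{BFT2} treats $\osp(2n+1|2n)$, which is not of cotangent type, and \cite{Me} treats the duality for $\osp(2n|2n)$ in the opposite direction.

\subsection{The method}
Following \cite{BF,BFGT,BFT}, we compute a deequivariantized Ext algebra $\fE$. In \cite{BFT} this is done with global cohomology and a Kostant slice. Whittaker sheaves have no useful global cohomology, and we use the Poisson bracket instead. We first show that $\fE$ lies between the ring of polynomials on a symplectic vector space and its fraction field. The bracket makes $\fE$ stable under differentiation. Since $\fE$ has no elements of negative degree, it consists of polynomials.

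The other tools are borrowed. Purity by contraction goes back to Kazhdan and Lusztig, and we use it in the form of \cite{Br}. Purity and reduction to positive characteristic for twisted Gaiotto categories are studied in \cite{TY2}. Commutativity by fusion and the use of localization are as in \cite{BFN,Me}. The bracket arising from loop rotation appears in \cite[\S3.1]{BFT} and \cite{BZSV}.

One part of \cite[Theorem 2.2.1]{BFT} is not generalized here: we do not construct the fusion product on the Whittaker category, and make no claim about monoidality.

\section{A coherent realization of the Whittaker category}

\subsection{The groups}\label{setup}
We consider two cases. In each we have a group $G$ with a cocharacter $\eta$. Let $L$ be the centralizer of $\eta$, and $U$ the unipotent subgroup given by the positive $\eta$-weights. We also have a character $\psi\colon U\to\mathbb G_a$ of $\eta$-weight one, and a subgroup $K\subset L$ fixing $\psi$.

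\smallskip
(O) Let $N=M+1+2m$ with $M\geq2$ and $m\geq1$ (the case $m=0$ is \cite{BFT}). Take an orthogonal decomposition
\[
\C^N=\C^M\oplus\C v\oplus\bigoplus_{i=1}^m(\C e_i\oplus\C e_{-i})
\]
with $e_{\pm i}$ isotropic and $(v,v)=(e_i,e_{-i})=1$. Put $G=\SO_N$ and $K=\SO_M$. Let $\eta$ have weight $\pm(m+1-i)$ on $e_{\pm i}$ and weight $0$ on $\C^M\oplus\C v$. Thus $L=\GL_1^m\times\SO_{M+1}$. Put $\psi(u)=\sum_{i<m}(ue_{i+1},e_{-i})+(uv,e_{-m})$.

\smallskip
(F) Let $G=\mathrm{PSp}_6$. Write $\C^6=\C^3\otimes\C^2=\C^2_1\oplus\C^2_0\oplus\C^2_{-1}$, with $\C^3$ orthogonal and $\C^2$ symplectic. Let $\eta$ have weight $j$ on $\C^2_j$, so that $L=(\GL(\C^2_1)\times\GL(\C^2_0))/\mathbb G_m$. Let $K=\PGL_2$ be the diagonal subgroup, and let $\psi$ be the trace of the block $\Hom(\C^2_0,\C^2_1)$.

\smallskip
Put $G_s=K^\vee$, $G_b=G^\vee$ and $\Ge=G_s\times G_b$. Let $V_s,V_b$ be the defining representations of $G_s,G_b$, except that in case (F) $V_b$ is the spin representation of $G_b=\mathrm{Spin}_7$. One of them is orthogonal and the other is symplectic. So $V=\Hom(V_s,V_b)$ is symplectic. It is the odd part of $\osp(2k|2l)$, resp.\ $\mathfrak f(4)$, and $\Ge$ is the even part of the corresponding supergroup $\mathsf G$.

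Write $\Gr=\Gr_G$. The Satake sheaf of a representation $W$ of $G_s$ or $G_b$ is denoted $\cS(W)$, or $\IC_\lambda$ if $W$ is irreducible of highest weight $\lambda$. Dominance for $G$ refers to a Borel subgroup containing $U$. Let $T\subset K$ be a maximal torus, $r=\dim T$, and let $Z$ be the centralizer of $T$ in $G$. It is $T\times\SO_{N-2r}$, resp.\ $\GL_3/\{\pm1\}$. In both cases:

\smallskip
(Z) $U\cap Z$ is a maximal unipotent subgroup of $Z$, and $\psi$ is nondegenerate on it.
\smallskip

The central embedding $T\subset Z$ is dual to a map $Z^\vee\to T^\vee\subset G_s$. Through it $Z^\vee\subset G_b$ acts on representations of $G_s$, and each $\theta\in X_*(T)$ is a character of $Z^\vee$.

We have $\cS(V_b)=\IC(Q)$ and $\cS(V_s)=\IC(Q_K)$, where $Q_K=Q\cap\Gr_K$. In case (O), $Q$ and $Q_K$ are the quadrics of isotropic lines in $\C^N$ and $\C^M$. In case (F), $Q$ is the Lagrangian Grassmannian of $\C^6$, and $Q_K=\{\C^3\otimes\ell\}\cong\mathbb P^1$. The normal space at $y\in Q_K$ is $y^*\otimes(\C^M)^\perp$, resp.\ $\ell^{-2}\otimes(\Sym^2\C^3/\C)$. The weights of $\eta$ on it are $-d,\dots,d$, each once, where $d=m$, resp.\ $d=2$. Hence:

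\smallskip
(Q) $Q_K\subset Q$ has codimension $2d+1$. For $y\in Q_K^T$, the set $U(\bF)y\cap Q=Uy$ of points attracted to $y$ by $\eta$ is $\mathbb A^d$. The torus $T$ acts on the normal space at $y$ by a single weight $\epsilon_y\neq0$, and the $\epsilon_y$ span $\mathfrak t^*$.

\subsection{The Whittaker category}\label{whit}
We work with dg categories of D-modules; see \cite{G2,TY1} for the formalism. Put $\chi=\operatorname{Res}\psi\,dt\colon U(\bF)\to\mathbb G_a$, and let $\cL$ denote the pullback of the exponential D-module under $\chi$. Let $\Whit\subset D(\Gr)$ be the full subcategory of $(U(\bF),\chi)$-equivariant objects. The group $K(\bF)$ acts on it. Put $\widetilde\cC=\Whit^{K(\bO)}$. Let $\cC\subset\widetilde\cC$ consist of the \emph{locally compact} objects, that is, those which are compact in $\Whit$.

The left adjoint $\Av$ to $\Whit\subset D(\Gr)$ is defined on holonomic objects. It is the colimit of the $!$-averaging functors $\Av_n$ for the groups $U_n=t^{-n\eta}U(\bO)t^{n\eta}$. It commutes with $K(\bF)$ and with right convolution. Put $E_0=\Av(\delta_0)$, where $\delta_0$ is the delta module at the base point, and
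\[
P(W_s\boxtimes W_b)=\cS(W_s)*E_0*\cS(W_b),\qquad P_{\mu,\lambda}=\IC_\mu*E_0*\IC_\lambda .
\]
Let $\gamma(s)$ be the product of $\eta(s)$ and the loop rotation $t\mapsto st$. This action of $\mathbb G_m$ preserves $\chi$, and it is the loop rotation on $\Gr_K$. Adding $\gamma$-equivariance to the definition of $\cC$ gives a category $\cC_\hbar$, where $H^\bullet_{\mathbb G_m}(\mathrm{pt})=\C[\hbar]$.

Pairing with the character $\det\operatorname{Lie}(U)$ of $L$ defines the \emph{height} of a coweight, and of a component of $\Gr_L$. Let $X_n\subset\Gr$ be the union of the $U(\bF)$-orbits through the points of $\Gr_L$ of height $n$. Then $X_{\leq n}$ is closed. A point of $\Gr_L$ is \emph{relevant} if $\chi$ is trivial on its stabilizer in $U(\bF)$. Let $Y_n$ be the closed set of relevant points of height $n$. As usual, $!$-restriction identifies the Whittaker category of $X_n$ with $D(Y_n)$.

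Let $\cC_{\leq n}\subset\cC$ consist of the objects supported on $X_{\leq n}$. For such $\cF$ put $J_n\cF=i_{Y_n}^!\cF[n]$. The functor $J_n$ has kernel $\cC_{\leq n-1}$ and a fully faithful left adjoint $\Delta_n=\Av[-n]$. The \emph{perverse $t$-structure} is the one for which ${}^p\cC^{\leq0}$ is generated under extensions by all $\Delta_n\cG$ with $\cG\in{}^pD^{b,\leq0}_{K(\bO)}(Y_n)$. Its existence will follow from our proof.

\subsection{The main theorem}
Let $\fG$ be the polynomial algebra $\C[V]$, with linear functions in degree $1$ and zero differential. Let $\Lambda$ be the exterior algebra of $V$. The Koszul equivalence
\[
\varkappa\colon D^{\Ge}_{\rm fd}(\Lambda)\to D^{\Ge}_\perf(\fG)
\]
takes $W\in\Rep(\Ge)$ to $W\otimes\fG$, see \cite[\S2.2]{BFT}. Its source is the bounded derived category of finite dimensional equivariant $\Lambda$-modules. With coefficients in super vector spaces it becomes $D^b\Rep(\underline{\mathsf G})$.

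The derived Satake equivalence \cite[Theorem 5]{BF} identifies the Hecke categories of $K$ and $G$ with $D_\perf^{G_s}(\Sym(\fg_s[-2]))$ and $D_\perf^{G_b}(\Sym(\fg_b[-2]))$. These act on $D^{\Ge}_\perf(\fG)$ through the two moment maps of $V$, which we normalize up to sign. Let $\mathcal N\subset V$ be the zero set of the invariants of positive degree.

\begin{thm}\label{main}
In cases \textup{(O)} and \textup{(F)} the following hold.

\textup{(a)} There is an equivalence $\Phi\colon D^{\Ge}_\perf(\fG)\to\cC$ taking $W\otimes\fG$ to $P(W)$. It intertwines the actions of both derived Satake categories.

\textup{(b)} The functor $\Phi\circ\varkappa$ takes the tautological $t$-structure to the perverse one. In particular, the irreducible perverse sheaves are the $P_{\mu,\lambda}$.

\textup{(c)} The category $\cC$ is the bounded derived category of its perverse heart. With coefficients in super vector spaces it is $D^b\Rep(\underline{\mathsf G})$.

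\textup{(d)} The compact objects of $\widetilde\cC$ are the images under $\Phi$ of the complexes supported on $\mathcal N$.
\end{thm}

The proof occupies the rest of this section.

\subsection{Relevant orbits}
Write $\IC^L_\lambda$ for the Satake sheaves on $\Gr_L$.

\begin{lem}\label{orbits}
\textup{(a)} $Y_n$ is empty for $n<0$, and $Y_0=\Gr_K$.

\textup{(b)} If $\lambda$ is $G$-dominant of height $n$, then $\IC_\mu*\IC^L_\lambda$ is a perverse sheaf on $Y_n$. Every irreducible $K(\bO)$-equivariant perverse sheaf on $Y_n$ is a direct summand of such a convolution.
\end{lem}

\begin{proof}
Right convolution with a spherical perverse sheaf preserves perversity \cite[Proposition 6]{G1}. We check the rest case by case.

(O) A point of $\Gr_L$ is a pair $(t^a,\Lambda')$, where $a\in\mathbb Z^m$ and $\Lambda'\subset\bF^{M+1}$ is a self-dual lattice. Its height is $\sum(N-2i)a_i$. By the formula for $\psi$, it is relevant iff $a_1\geq\dots\geq a_m$ and $t^{a_m}v\in\Lambda'$. Since $(v,v)=1$, this forces $a_m\geq0$. If $a_m=0$, then $\bO v$ splits off $\Lambda'$, so $\Lambda'\in\Gr_K$. This proves (a).

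By \cite[Lemmas 2.3.2, 2.3.3, Corollary 2.6.3]{BFT}, the irreducible $K(\bO)$-equivariant perverse sheaves on $\Gr_{\SO_{M+1}}$ are the convolutions $\IC_\mu*\IC_\nu$. As $K(\bF)$ fixes $v$, the condition $t^{a_m}v\in\Lambda'$ holds on the support of such a sheaf iff it holds on $\overline\Gr{}^\nu_{\SO_{M+1}}$. This means $a_m\geq\nu_1$. So the sheaf on the component $a$ has relevant support iff $\lambda=(a,\nu)$ is $G$-dominant.

(F) A point of $\Gr_L$ is a pair of lattices $\Lambda_1,\Lambda_0\subset\bF^2$ up to common scaling. Its height is $5a$, where $a$ is the relative length of $\Lambda_0/\Lambda_1$. It is relevant iff the trace is integral on $\Hom(\Lambda_0,\Lambda_1)$, that is, iff $\Lambda_1\subset\Lambda_0$. This proves (a).

Thus $Y_{5a}$ consists of the pairs of vertices $(x_1,x_0)$ of the tree $\Gr_{\PGL_2}$ whose distance is at most $a$ and congruent to $a$ modulo $2$. Let $o$ be the base vertex. The $K(\bO)$-orbits are classified by the lengths $(\mu,\nu_1,\nu_0)$ of the legs of the tripod with ends $o,x_1,x_0$. The stabilizer of a tripod is an extension of the stabilizer in $\PGL_2$ of at most three points of $\mathbb P^1$ by a pro-unipotent group. So it is connected.

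Define $\lambda$ by $(a,\nu_1,\nu_0)=(\lambda_1+\lambda_2,\lambda_1-\lambda_2,2\lambda_3)$. The conditions $\nu_1+\nu_0\leq a$ and $\nu_1+\nu_0\equiv a\pmod 2$ say exactly that $\lambda$ is a dominant coweight of $\mathrm{PSp}_6$. The orbit $(\mu,\nu_1,\nu_0)$ is dense in the support of $\IC_\mu*\IC^L_\lambda$. The convolution map is bijective over it, because a tripod has only one center. By the decomposition theorem the IC sheaf of the orbit is a direct summand.
\end{proof}

Part (a) has two consequences. First, $E_0$ is clean: it is both the $!$-extension and the $*$-extension of $\omega\otimes\cL$ from the orbit of the base point. Second, $\cG\mapsto\cG*E_0$ is fully faithful on $D^b_{K(\bO)}(\Gr_K)$.

\begin{lem}\label{gen}
If $\lambda$ has height $n$, then $P_{\mu,\lambda}\in\cC_{\leq n}$ and $J_nP_{\mu,\lambda}=\IC_\mu*\IC^L_\lambda$. As a thick subcategory, $\cC_{\leq n}$ is generated by the $P_{\mu,\lambda}$ with $\lambda$ of height at most $n$. Moreover $\cC=\bigcup_n\cC_{\leq n}$. The same holds for $\cC_\hbar$.
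\end{lem}

\begin{proof}
We have $P_{\mu,\lambda}=\Av(\IC_\mu*\IC_\lambda)$, which is locally compact. The variety $\overline\Gr{}^\lambda$ lies in $X_{\leq n}$. It meets $X_n$ in the open subset $U(\bO)\overline\Gr{}^\lambda_L$, which is a bundle of $n$-dimensional affine spaces over $\overline\Gr{}^\lambda_L$. On this subset $\IC_\lambda$ is the $!$-average of $\IC^L_\lambda[-n]$ along $U(\bO)$. Hence $J_n\Av(\IC_\lambda)=\IC^L_\lambda$. Now convolve with $\IC_\mu$.

By compactness any $\cF\in\cC$ lies in some $\cC_{\leq n}$, and $J_n\cF$ is compact in $D(Y_n)$. There are finitely many $K(\bO)$-orbits in its support, so $J_n\cF\in D^b_{K(\bO)}(Y_n)$. By Lemma~\ref{orbits}(b), $\Delta_nJ_n\cF$ lies in the thick subcategory generated by the $\Delta_nJ_nP_{\mu,\lambda}$. The cones of $\Delta_nJ_n\cF\to\cF$ and of $\Delta_nJ_nP_{\mu,\lambda}\to P_{\mu,\lambda}$ lie in $\cC_{\leq n-1}$. We conclude by induction, starting from $\cC_{\leq-1}=0$.
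\end{proof}

\subsection{Costalks}
For $\theta\in X_*(T)$ and $W\in\Rep(G_b)$, let $C_\theta(W)$ be the costalk of $E_0*\cS(W)$ at $t^\theta$. Let $i\colon O_\theta\to\Gr$ be the $U(\bF)$-orbit of $t^{-\theta}$. Cleanness of $E_0$ and base change give
\begin{equation}\label{costalk}
C_\theta(W)=R\Gamma(O_\theta,\cL\otimes i^!\cS(W^*)).
\end{equation}

\begin{prop}\label{parity}
Let $W$ be irreducible of highest weight $\lambda$.

\textup{(a)} $C_\theta(W)$ lives in degrees $\geq\dim K(\bO)t^\theta$.

\textup{(b)} It lives in degrees congruent to $\dim\Gr^\lambda$ modulo $2$, and its total dimension is $\dim\Hom_{Z^\vee}(\theta,W)$.
\end{prop}

\begin{proof}
(a) Put $d_n=\dim U_n/U(\bO)$. The complex $\Av_n\cS(W)[-d_n]$ is the $!$-pushforward of a perverse sheaf under the affine map $U_n\times^{U(\bO)}\overline\Gr{}^\lambda\to\Gr$. So it lies in ${}^pD^{\geq0}$. It is smooth along the $K(\bO)U_n$-orbit of $t^\theta$. Since $\theta$ has height zero, this orbit has dimension $\dim K(\bO)t^\theta+d_n$ for large $n$. Hence the costalk of $\Av_n\cS(W)$ at $t^\theta$ lives in degrees $\geq\dim K(\bO)t^\theta$. Pass to the colimit.

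(b) \emph{Reduction to characteristic $p$.} The right side of \eqref{costalk} is a costalk of the Fourier transform of $\mathcal M=\chi_*i^!\cS(W^*)$, taken at a nonzero point. The cocharacter $\eta$ makes $\mathcal M$ equivariant under dilations of $\mathbb A^1$. So this costalk is the space of vanishing cycles of $\mathcal M$ at $0$. This is true both for D-modules and for $\ell$-adic sheaves over $\overline{\mathbb F}_p$, with $\cL$ the Artin--Schreier sheaf. The graded dimension of the vanishing cycles is the same over $\C$ and for large $p$ \cite[\S6.1]{BBD}. Lemma~\ref{orbits}(a), property (Z) and formula \eqref{costalk} remain valid for large $p$. So we may work over a finite field, with $\cS(W)$ pure of weight $0$.

\emph{Purity.} By \eqref{costalk}, $C_\theta(W)$ has weights $\geq0$. On the other hand, it is the colimit of the costalks at $t^\eta$ of the translates $\cF_n=t^{\eta-\theta}\cdot\Av_n\cS(W)$. These complexes have weights $\leq0$. Translation by $t^\eta$ conjugates $\gamma$ to the loop rotation, and $(U_1,\chi)$ to $(U(\bO),\psi|_{t=0})$. So for large $n$, $\cF_n$ is equivariant under the loop rotation and under $(U(\bO),\psi|_{t=0})$.

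Let $j\colon\Gr^\eta\to\Gr$ be the inclusion and $\pi\colon\Gr^\eta\to Gt^\eta$ the contraction by loop rotation. By Braden's theorem \cite{Br}, $\pi_*j^!\cF_n$ is also computed by $*$-restriction to the repelling set followed by $!$-pushforward. So it has weights $\leq0$. The preimage of the open cell $Ut^\eta\subset Gt^\eta$ is the single orbit $U(\bO)t^\eta$, which is a bundle of affine spaces over the cell. By equivariance, $\pi_*j^!\cF_n$ on the cell is the costalk of $\cF_n$ at $t^\eta$, tensored with a shifted rank one local system that is pure of weight $0$. Hence this costalk has weights $\leq0$, and $C_\theta(W)$ is pure.

\emph{Localization.} By purity, the $T$-equivariant version of \eqref{costalk} is a free $H_T^\bullet(\mathrm{pt})$-module with space of generators $C_\theta(W)$. It suffices to compute it after inverting the nonzero homogeneous elements of $H_T^\bullet(\mathrm{pt})$.

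We have $\Gr^T=\Gr_Z$ and $O_\theta^T=(U\cap Z)(\bF)t^{-\theta}$. Apply the localization theorem to $O_\theta$, and also to the set of points attracted to $O_\theta^T$ by a generic cocharacter of $T$. Both sets have fixed locus $O_\theta^T$. Thus we may replace $O_\theta$ by $O_\theta^T$, and $\cS(W^*)$ by its constant term on $\Gr_Z$. On the component of $t^{-\theta}$, the constant term is the Satake sheaf of $W^*|_{Z^\vee}$, shifted by an integer congruent to $\langle2\rho_G,\theta\rangle$ modulo $2$ \cite[\S5.3]{BD}.

By (Z) the geometric Casselman--Shalika formula \cite[Theorem 1]{FGV} applies. For the central coweight $-\theta$ it says that the $\cL$-twisted cohomology of a Satake sheaf along $O_\theta^T$ lives in degree $0$, and is the multiplicity space of the character $-\theta$. Its dimension is therefore $\dim\Hom_{Z^\vee}(\theta,W)$. If this is nonzero, then $\theta$ is a weight of $W$, and $\langle2\rho_G,\theta\rangle\equiv\dim\Gr^\lambda\pmod2$.
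\end{proof}

\subsection{Deequivariantized Ext algebra}
The action of $\Rep(\Ge)$ on $\cC$ defines a graded $\Ge$-algebra $\fE$ such that
\[
\Ext^\bullet_\cC(P(W),P(W'))=(\Hom(W,W')\otimes\fE)^{\Ge}.
\]
We regard morphisms as matrices with entries in $\fE$, and composition is matrix multiplication. Similarly $\cC_\hbar$ defines an algebra $\fE_\hbar$. Put $H_K=H_K^\bullet(\mathrm{pt})=\fE^{\Ge}$.

\begin{lem}\label{ext}
\textup{(a)} $\fE$ and $\fE_\hbar$ vanish in negative degrees.

\textup{(b)} $\fE_\hbar$ has no $\hbar$-torsion, and $\fE_\hbar/\hbar\fE_\hbar=\fE$.

\textup{(c)} $(\Hom(W_s,W_b)\otimes\fE)^{\Ge}$ is a free $H_K$-module of rank $\dim\Hom_{Z^\vee}(W_s,W_b)$.

\textup{(d)} The Hecke actions give a map $\mathbf m\colon\fg_s\oplus\fg_b\to\fE_\hbar^2$ such that $[\mathbf m(x),a]=\pm\hbar\,x(a)$ for $a\in\fE_\hbar$. The sign depends only on the summand containing $x$. The subalgebra $\fE^{G_b}=\Sym(\fg_s[-2])$ is central in $\fE$.
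\end{lem}

\begin{proof}
Let $W_s,W_b$ be irreducible, and let $\cG$ be the $!$-restriction of $E_0*\cS(W_b)$ to $\Gr_K$. By adjunction the space in (c) is $\Ext^\bullet_{K(\bO)}(\cS(W_s),\cG)$, and similarly with $\hbar$. Proposition~\ref{parity}(a) says that $\cG\in{}^pD^{\geq0}$. This proves (a).

The stalk of $\cS(W_s)$ at $t^\theta$ has dimension equal to the weight multiplicity $\dim W_s(\theta)$, and all its stalks live in degrees of one parity. Each $K(\bO)$-orbit is simply connected and paved by cells indexed by its $T$-fixed points. Filter by orbits and use Proposition~\ref{parity}(b). We find that the nonequivariant $\Ext^\bullet(\cS(W_s),\cG)$ lives in degrees of one parity, and has dimension
\[
\sum_{\theta\in X_*(T)}\dim W_s(\theta)\cdot\dim\Hom_{Z^\vee}(\theta,W_b)=\dim\Hom_{Z^\vee}(W_s,W_b).
\]
So the spectral sequences for $K$- and $(K\times\mathbb G_m)$-equivariant Ext degenerate. This proves (b) and (c).

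By \cite[Theorem 5]{BF}, the deequivariantized Ext algebra of the unit of the Hecke category with loop rotation is the asymptotic enveloping algebra $U_\hbar$. Acting on $E_0$ gives $\mathbf m$. The equivalence is monoidal and takes $\cS(W)$ to the Harish-Chandra bimodule $U_\hbar\otimes W$. Hence, for $x\in\fg_b$, the morphisms $x*\mathrm{id}_{\cS(W)}$ and $\mathrm{id}_{\cS(W)}*x$ differ by $\hbar$ times the action of $x$ on $W$. A morphism $a$ from $E_0$ to $P(W_s\boxtimes W)$ commutes with right convolution by $x$. This gives the commutator formula, and $\fg_s$ is treated in the same way. Finally, $\fE^{G_b}=\Sym(\fg_s[-2])$ because $\cG\mapsto\cG*E_0$ is fully faithful. It is central by the commutator formula and (b).
\end{proof}

\subsection{Some invariant theory}
For $a\in V$ let $a^t\colon V_b\to V_s$ be the adjoint map. Then $a^ta\in\fg_s$.

\begin{lem}\label{inv}
\textup{(a)} The map $a\mapsto a^ta$ identifies $\fG^{\Ge}$ with $\C[\fg_s]^{G_s}$. In particular, $\fG^{\Ge}$ and $H_K$ are polynomial rings in $r$ variables with the same Hilbert series.

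\textup{(b)} A general fiber of $V\to\operatorname{Spec}\fG^{\Ge}$ is a single orbit. The $\fG^{\Ge}$-module $(\Hom(W_s,W_b)\otimes\fG)^{\Ge}$ has rank $\dim\Hom_{Z^\vee}(W_s,W_b)$.
\end{lem}

\begin{proof}
The map $V\to\fg_s$ is surjective, and its fiber over an invertible element is one $G_b$-orbit. In case (O) this is Witt's theorem, since $\dim V_s<\dim V_b$. In case (F) it is the transitivity of $\mathrm{Spin}_7$ on orthonormal pairs in $\C^8$. Igusa's criterion \cite{PV} now gives $\fG^{G_b}=\C[\fg_s]$, whence (a). Also, the fiber over an invertible regular semisimple class is one $\Ge$-orbit.

Each weight of $V_s$ is the character of $Z^\vee$ on exactly one line in $V_b$. Let $a$ be a general $Z^\vee$-equivariant map $V_s\to V_b$. Then $a^ta$ is a general element of $\operatorname{Lie}T^\vee$. If $(g_s,g_b)$ fixes $a$, then $g_s\in T^\vee$. So $g_b$ preserves each of these lines, which means $g_b\in Z^\vee$, and $g_s$ is the image of $g_b$. Thus the general fiber is $\Ge/Z^\vee$. Frobenius reciprocity gives the rank.
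\end{proof}

\subsection{Calculation of the Ext algebra}
Put
\[
B=H_K^\bullet(Q_K)=\Ext^\bullet_\cC(P(V_s),P(V_s))=(\End V_s\otimes\fE)^{\Ge}.
\]
Its elements are matrices with entries in $\fE^{G_b}$, which is central. The algebra $B$ is finite over $H_K$, and restriction to the fixed points embeds it in $\prod_{y\in Q_K^T}\C[\mathfrak t]$.

By \eqref{costalk} and (Q), $C_\theta(V_b)$ is zero if $t^\theta\notin Q_K$. If $t^\theta\in Q_K$, it is $R\Gamma(\mathbb A^d,\omega)[-\dim Q]$, a line in degree $\dim Q_K+1$. So the $!$-restriction of $P(V_b)$ to $\Gr_K$ is $\IC(Q_K)[-1]$. Consequently there is a matrix $h\in(\Hom(V_s,V_b)\otimes\fE^1)^{\Ge}$ such that
\[
\Ext^\bullet(P(V_s),P(V_b))=hB,\qquad\Ext^\bullet(P(V_b),P(V_s))=Bh^t.
\]
The second equality follows from the first by transposing matrices.

\begin{lem}\label{comm}
\textup{(a)} The element $h^th\in B$ restricts at each $y\in Q_K^T$ to a nonzero multiple of $\epsilon_y$.

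\textup{(b)} The entries of $h$ commute with each other.
\end{lem}

\begin{proof}
In $D^b_{K(\bO)}(\Gr)$ we have the Gysin map $g\colon\IC(Q_K)\to\IC(Q)[2d+1]$ and the restriction map $g'\colon\IC(Q)\to\IC(Q_K)[2d+1]$. Write $\Av(g)=hb$ and $\Av(g')=b'h^t$ with $b,b'\in B$. Then $b'(h^th)b=g'g$ is the Euler class of the normal bundle, which restricts to $\epsilon_y^{2d+1}$ at $y$. Since $h^th$ has degree $2$, this proves (a). It also shows that $b$ is not a zero divisor in $B$.

Next we show that the entries of $\Av(g)$ commute. The functor $\Av$ is linear over both Hecke categories. So it suffices to show that
\[
g^{(2)}=(g*\mathrm{id})\circ(\mathrm{id}*g)\colon\ \cS(V_s)*\cS(V_s)\to\cS(V_b)*\cS(V_b)[4d+2]
\]
intertwines the commutativity constraints. Up to sign, $g^{(2)}$ is the direct image of the Gysin map of $Q_K\mathbin{\widetilde\times}Q_K\subset Q\mathbin{\widetilde\times}Q$.

Move the two points to $z$ and $-z$. The embedding extends to a $K$-equivariant embedding of smooth proper families over $\mathbb A^1$. For $z\neq0$ it is $Q_K\times Q_K\subset Q\times Q$, whose Gysin map commutes with the flip. The direct images of the constant sheaves on the Beilinson--Drinfeld Grassmannian are locally acyclic over $\mathbb A^1$. So taking nearby cycles gives the same commutation at $z=0$. The flips of the unshifted constant sheaves specialize to the commutativity constraints of the Satake categories, signs included, since they induce the ordinary flips on $H^\bullet(Q_K)^{\otimes2}$ and $H^\bullet(Q)^{\otimes2}$. This proves the claim.

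Since $B$ is finite and torsion free over $H_K$, there is $b''\in B$ with $bb''=c\in H_K\setminus\{0\}$. Then $hc=\Av(g)b''$ has commuting entries, because the entries of $b''$ are central. By Lemma~\ref{ext}(c,d), $c$ is central and is not a zero divisor in $\fE$. This proves (b).
\end{proof}

We obtain a graded equivariant homomorphism $\phi\colon\fG\to\fE$ taking the tautological matrix to $h$. Let $\fD$ be the graded Weyl algebra. It is generated over $\C[\hbar]$ by $V^*$ in degree $1$, with relations $[u,u']=\hbar\langle u,u'\rangle$, where $\langle\,,\rangle$ is the symplectic form.

\begin{prop}\label{iso}
The map $\phi$ is an isomorphism. After rescaling $h$, it lifts to an isomorphism $\fD\cong\fE_\hbar$, and $\mathbf m$ modulo $\hbar$ is the comoment map of $V$, up to the signs in Lemma~\ref{ext}\textup{(d)}.
\end{prop}

\begin{proof}
\emph{Step 1: invariants.} The characteristic polynomial of $h^th$ has coefficients in $\phi(\fG^{\Ge})\subset H_K\subset\C[\mathfrak t]$. By the Cayley--Hamilton theorem and Lemma~\ref{comm}(a), every $\epsilon_y$ is integral over $\phi(\fG^{\Ge})$. The $\epsilon_y$ span $\mathfrak t^*$, so this ring has dimension $r$. By Lemma~\ref{inv}(a), $\phi\colon\fG^{\Ge}\to H_K$ is injective, and hence bijective.

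\emph{Step 2: the generic point.} The kernel of $\phi$ is a $\Ge$-stable ideal containing no nonzero invariants. So its zero set maps onto $\operatorname{Spec}\fG^{\Ge}$. General fibers are single orbits, so the zero set is all of $V$, and $\phi$ is injective. By Lemmas~\ref{ext}(c) and~\ref{inv}(b), corresponding isotypic components of $\fG$ and $\fE$ have the same finite rank over $H_K$. Since $\fE$ is torsion free and $H_K$ is central,
\[
\C[V]=\fG\subset\fE\subset\C(V).
\]
In particular $\fE$ is commutative.

\emph{Step 3: the Poisson bracket.} By Lemma~\ref{ext}(b), the commutator in $\fE_\hbar$ induces an invariant Poisson bracket of degree $-2$ on $\fE$. It extends uniquely to $\C(V)$. We have $\{\fE^0,\fG^1\}\subset\fE^{-1}=0$. So $\fE^0$ Poisson commutes with all of $\C(V)$, in particular with the image of $\mathbf m$. By Lemma~\ref{ext}(d) it consists of invariants, so $\fE^0=\C$.

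Hence the bracket restricts to an invariant skew form on $\fG^1=V^*$. This form is nonzero: otherwise the bracket would vanish on $\C(V)$, contrary to Lemma~\ref{ext}(d). The representation $V$ is irreducible, except for $M=2$, when it is the sum of two irreducibles with opposite nonzero $\SO_2$-weights. In either case the form is a nonzero multiple of $\langle\,,\rangle$. Rescale $h$ to make the two equal.

\emph{Step 4: no poles.} The derivations $\{u,\cdot\}$ with $u\in V^*$ are exactly the constant vector fields on $V$. They preserve $\fE$ and lower the degree by one. If $f\in\fE^i$, then all partial derivatives of $f$ of order $i+1$ lie in $\fE^{-1}=0$. So the rational function $f$ is a polynomial, and $\fE=\fG$.

Finally, $\fE_\hbar^1=V^*$ and $\fE_\hbar^0=\C$, so $[u,u']=\hbar\langle u,u'\rangle$ in $\fE_\hbar$. The resulting map $\fD\to\fE_\hbar$ is an isomorphism modulo $\hbar$, hence an isomorphism by Lemma~\ref{ext}(a,b). Modulo $\hbar$, the element $\pm\mathbf m(x)$ is a quadratic Hamiltonian for the action of $x$, and there is only one such.
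\end{proof}

\subsection{Formality and the spherical Hecke actions}
Let $\mathcal P\subset\cC$ and $\mathcal P_\hbar\subset\cC_\hbar$ be the full dg subcategories with objects $P(W)$.

\begin{lem}\label{formal}
The dg categories $\mathcal P$ and $\mathcal P_\hbar$ are formal, together with the actions on them of the monoidal dg categories formed by the Satake sheaves of $K$ and $G$.
\end{lem}

\begin{proof}
We use the Kirillov model \cite[\S1.6]{G2}. It identifies $\Whit$ with the category of objects which are equivariant under $\eta(\mathbb G_m)\ltimes\ker\chi$ and are killed by $*$-averaging along $U(\bF)/\ker\chi=\mathbb G_a$. This identification commutes with $K(\bF)$, with $\gamma$ and with right convolution. Up to a shift, it takes $E_0$ to the $*$-extension from the base orbit of $\chi^!j_!\C$, where $j\colon\mathbb G_m\to\mathbb A^1$. This object is ind-regular holonomic.

By the Riemann--Hilbert correspondence and an isomorphism $\C\cong\overline{\mathbb Q}_\ell$, all the categories in the lemma can therefore be computed with $\ell$-adic sheaves. The groups and sheaves involved are defined over a number field, whose Galois group then acts. Choose a Galois element $\sigma$ that multiplies $\hbar$ by a number $q$ which is not a root of unity, and choose $q^{1/2}$. With the usual half twists, $\sigma$ fixes the Satake sheaves and acts on $\Ext^i$ between them by $q^{i/2}$.

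On $V^*\subset\fD=\fE_\hbar$, the element $\sigma$ commutes with $\Ge$ and multiplies the symplectic form by $q$. So it acts by $q^{1/2}z$, where $z$ is a central element of $\Ge$. Twist the isomorphisms $\sigma\cS(W)\cong\cS(W)$ by $z$. Then $\sigma$ acts by $q^{i/2}$ on $\Ext^i$ in $\mathcal P$ and $\mathcal P_\hbar$ as well.

Now Deligne's argument applies, as in \cite{BF}. Consider the complexes of $\C[\sigma^{\pm1}]$-modules on whose $i$-th cohomology $\sigma$ acts by $q^{i/2}$ for all $i$. They are closed under tensor product over $\C$. The mapping spaces between them are discrete, because modules with distinct eigenvalues have no Ext's. So taking cohomology identifies this symmetric monoidal $\infty$-category with the ordinary category of graded vector spaces. All our Hom complexes, compositions and convolution maps lie in it. Hence they are determined by their cohomology.
\end{proof}

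By Lemma~\ref{formal} and Proposition~\ref{iso}, $\mathcal P$ is equivalent to the dg category of the free modules $W\otimes\fG$, and the Hecke actions on it are given by the moment maps. By Lemma~\ref{gen}, $\mathcal P$ generates $\cC$. This proves Theorem~\ref{main}(a).

\subsection{The $t$-structure}
Transport the tautological $t$-structure to $\cC$ by $\Phi\circ\varkappa$. It is bounded, and its heart is a finite length category with simple objects $P_{\mu,\lambda}$. By Lemma~\ref{gen} it restricts to each $\cC_{\leq n}$. By Lemmas~\ref{orbits} and~\ref{gen}, $J_n$ takes the simple objects of $\cC_{\leq n}$ to perverse sheaves or to zero. So $J_n$ is exact, and its left adjoint $\Delta_n$ is right exact. This gives ${}^p\cC^{\leq0}\subset\cC^{\leq0}$.

Conversely, let $\cF\in\cC^{\leq0}\cap\cC_{\leq n}$. Then $\Delta_nJ_n\cF\in{}^p\cC^{\leq0}$, and the cone of $\Delta_nJ_n\cF\to\cF$ lies in $\cC^{\leq0}\cap\cC_{\leq n-1}$. By induction $\cF\in{}^p\cC^{\leq0}$. This proves Theorem~\ref{main}(b), and (c) follows from it.

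\subsection{Nilpotent support and compactness}
We adapt the argument of \cite[\S12]{AG}. Let $\widetilde\delta$ be the $!$-direct image of $\C$ under $\mathrm{pt}\to\mathrm{pt}/K$, viewed in the Hecke category of $K$. It is a compact generator of $D(\mathrm{pt}/K)$. Up to a shift, it is the Koszul complex on a set of free generators of $H_K$.

Convolution with $\widetilde\delta$ is the composition of the functor forgetting $K$-equivariance with its left adjoint. So $\widetilde\delta*\cF$ is compact in $\widetilde\cC$ for every $\cF\in\cC$. Conversely, let $\cF\in\widetilde\cC$ be compact. Then $\cF\in\cC$, since the forgetful functor has a continuous right adjoint. The unit of the Hecke category is a filtered colimit of finite extensions of shifts of $\widetilde\delta$. By compactness, $\cF$ lies in the thick subcategory generated by $\widetilde\delta*\cF$.

Thus the compact objects are generated by the $\widetilde\delta*P(W)$. By Theorem~\ref{main}(a), these correspond to $W$ tensored with the Koszul complex of $\fG$ on the generators of $\fG^{\Ge}$. Such objects generate the perfect complexes supported on $\mathcal N$. This proves (d) and completes the proof of Theorem~\ref{main}.

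\section{Complements}

\subsection{Loop rotation and quantization}
The following extends \cite[Theorem 3.1.1]{BFT}.

\begin{thm}\label{quantum}
In cases \textup{(O)} and \textup{(F)} there is an equivalence $D^{\Ge}_\perf(\fD)\simeq\cC_\hbar$. It takes $\fD$ to $E_0$ and commutes with the action of $\Rep(\Ge)$.
\end{thm}

\begin{proof}
The objects $P(W)$ generate $\cC_\hbar$ by Lemma~\ref{gen}. The dg category they form is formal by Lemma~\ref{formal}. Its deequivariantized Ext algebra is $\fD$ by Proposition~\ref{iso}.
\end{proof}

\subsection{Remaining cases}
Our argument does not cover the superalgebras $\osp(2k+1|2l)$ and $\mathfrak g(3)$, whose geometric models involve the Weil representation \cite{BFT2}. Nor does it address the Iwahori-equivariant conjecture of \cite[\S1.4]{BFT}.

\begin{thebibliography}{BFGT}

\bibitem[AG]{AG} D.~Arinkin, D.~Gaitsgory, \emph{Singular support of coherent sheaves and the geometric Langlands conjecture}, Selecta Math. 21 (2015).

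\bibitem[BBD]{BBD} A.~Beilinson, J.~Bernstein, P.~Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem[BD]{BD} A.~Beilinson, V.~Drinfeld, \emph{Quantization of Hitchin's integrable system and Hecke eigensheaves}, preprint.

\bibitem[BZSV]{BZSV} D.~Ben-Zvi, Y.~Sakellaridis, A.~Venkatesh, \emph{Relative Langlands duality}, arXiv:2409.04677.

\bibitem[BF]{BF} R.~Bezrukavnikov, M.~Finkelberg, \emph{Equivariant Satake category and Kostant--Whittaker reduction}, Mosc. Math. J. 8 (2008).

\bibitem[Br]{Br} T.~Braden, \emph{Hyperbolic localization of intersection cohomology}, Transform. Groups 8 (2003).

\bibitem[BFGT]{BFGT} A.~Braverman, M.~Finkelberg, V.~Ginzburg, R.~Travkin, \emph{Mirabolic Satake equivalence and supergroups}, Compos. Math. 157 (2021).

\bibitem[BFN]{BFN} A.~Braverman, M.~Finkelberg, H.~Nakajima, \emph{Ring objects in the equivariant derived Satake category from Coulomb branches}, Adv. Theor. Math. Phys. 23 (2019).

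\bibitem[BFT]{BFT} A.~Braverman, M.~Finkelberg, R.~Travkin, \emph{Orthosymplectic Satake equivalence}, Commun. Number Theory Phys. 16 (2022), arXiv:1912.01930.

\bibitem[BFT2]{BFT2} A.~Braverman, M.~Finkelberg, R.~Travkin, \emph{Orthosymplectic Satake equivalence, II}, arXiv:2207.03115.

\bibitem[FTY]{FTY} M.~Finkelberg, R.~Travkin, R.~Yang, \emph{Gaiotto conjecture for $\mathrm{Rep}_q(\mathrm F(4))$}, arXiv:2406.05521.

\bibitem[FU]{FU} M.~Finkelberg, I.~Ukraintsev, \emph{Hyperspherical equivariant slices and basic classical Lie superalgebras}, arXiv:2211.16007.

\bibitem[FGV]{FGV} E.~Frenkel, D.~Gaitsgory, K.~Vilonen, \emph{Whittaker patterns in the geometry of moduli spaces of bundles on curves}, Ann. of Math. 153 (2001).

\bibitem[G1]{G1} D.~Gaitsgory, \emph{Construction of central elements in the affine Hecke algebra via nearby cycles}, Invent. Math. 144 (2001).

\bibitem[G2]{G2} D.~Gaitsgory, \emph{The local and global versions of the Whittaker category}, arXiv:1811.02468.

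\bibitem[Me]{Me} D.~Mezer, \emph{Towards the relative Langlands duality for orthosymplectic pairs}, arXiv:2606.03187.

\bibitem[PV]{PV} V.~Popov, E.~Vinberg, \emph{Invariant theory}, in Algebraic Geometry IV, Springer, 1994.

\bibitem[TY1]{TY1} R.~Travkin, R.~Yang, \emph{Untwisted Gaiotto equivalence}, Adv. Math. 435 (2023).

\bibitem[TY2]{TY2} R.~Travkin, R.~Yang, \emph{Iwahori Gaiotto conjecture for cotangent type}, arXiv:2610.08243.

\end{thebibliography}

\end{document}
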